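\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Mb}{\overline{\mathrm{M}}}
\newcommand{\ovl}{\overline{\lambda}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
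\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\title{Integral Chern classes of conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the classes of the bundles of conformal blocks in the Grothendieck ring of $\Mb_{g,n}$, with integer coefficients, for every simple Lie algebra, level, tuple of weights and genus. This determines their Chern classes in the integral Chow ring, torsion included. The formula comes from a filtration of the dual bundle whose quotients are direct images of explicit rank one sheaves with no higher direct images. Over $\M_{g,n}$ it becomes a product formula.
\end{abstract}

\maketitle

\section{Introduction}

Fix a simple Lie algebra $\g$ and a level $\ell\ge 1$. To an $n$-tuple $\ovl$ of dominant weights of level $\ell$, Tsuchiya, Ueno and Yamada \cite{TUY} attach a vector bundle $\V$ of conformal blocks on the stack $\Mb_{g,n}$. For $g=0$, Fakhruddin \cite[Theorem 3.2]{F} expressed its Chern classes in the rational Chow ring through the residues of the KZ connection. In arbitrary genus, a closed formula for $c_1$ was given by Marian, Oprea and Pandharipande \cite{MOP}. The Chern character in rational cohomology was found by the same authors with Pixton and Zvonkine \cite{MOPPZ}, and their result was extended to a class of vertex algebras in \cite{DGT}. These formulae have denominators, and they say nothing about torsion, which is present as soon as $g>0$. The aim of this paper is to compute the Chern classes themselves.

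The main result, Theorem \ref{thm:main}, is a formula with integer coefficients for the class of $\V^\vee$ in $K^0(\Mb_{g,n})$, and so for its total Chern class in the integral Chow ring. There is no restriction on $\g$, $\ell$, $\ovl$ or $g$. We deduce it from a description of the bundle. For a suitable $m$ we write down a rank one sheaf on $\Mb_{g,n+m}$, generated by monomials in the equations of the boundary, and show that it has no higher direct images on $\Mb_{g,n}$. Up to an explicit line bundle, the symmetric part of its direct image is a locally free subsheaf $\W\subset\V^\vee$ which differs from $\V^\vee$ only along the boundary. At a node with smoothing parameter $t$, the summand of weight $\mu$ in the factorisation formula gets multiplied by $t^{\epsilon(\mu)}$, where
\[
\epsilon(\mu)=\bigl\lfloor |\mu|^2/2k\bigr\rfloor,\qquad k=\ell+\tfrac13 .
\]
As a result, $[\V^\vee]$ is a finite sum, over decorated stable graphs, of direct images of explicit line bundles. The proof rests on:
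\begin{itemize}
\item the description of principal subspaces of integrable modules by generators and relations,
\item the Kawamata--Viehweg vanishing theorem, with positivity supplied by the Hodge index theorem, and
\item a comparison, by sewing, of the order of a correlator at the boundary with the least energy of a flow on the dual graph.
\end{itemize}

Fakhruddin asked whether the Chern classes are tautological \cite[Question 7.3]{F}. Corollary \ref{cor:standard} is an integral statement of this kind: $[\V^\vee]$ is an integer combination of sheaves built on the boundary strata from cotangent lines and the cohomology of pluricanonical bundles. On $\Mb_{g,n}$ the coefficients come from a terminating procedure, and we do not have them in closed form. On $\M_{g,n}$ we do: Theorem \ref{thm:product} is a product formula in terms of characters of principal subspaces. It shows that the Chern classes carry torsion at primes unrelated to $\g$ and $\ell$ (Corollary \ref{cor:torsion}).

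The idea of describing conformal blocks on a smooth curve by the correlators of the currents of a nilpotent subalgebra is due to Stoyanovsky and Feigin \cite{SF}. For $\mathfrak{sl}_2$ it is closely related to the work of Bertram \cite{Be} and Thaddeus \cite{Th}. In genus $0$, Ramadas \cite{R} and Belkale \cite{B} proved that such correlators are square integrable for a weight with exponent $1/(\ell+h^\vee)$, and Belkale and Mukhopadhyay \cite{BM} proved a converse for the classical types and $G_2$. Our conditions are modelled on theirs, but we use the exponent $1/k$ and many more variables. Another description by polydifferentials is given by Looijenga \cite{L2}, and Riemann--Roch on symmetric powers was applied to the abelian case by Klevtsov and Zvonkine \cite{KZ}.

In \S\ref{sec:blocks} we collect what is needed about correlators and principal subspaces. We treat a single smooth curve in \S\ref{sec:smooth} and the universal stable curve in \S\ref{sec:stable}. The main formula is stated and proved in \S\ref{sec:formula}, and its restriction to $\M_{g,n}$ is worked out in \S\ref{sec:open}. Some questions are raised in \S\ref{sec:questions}.

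\subsection{Notation}
We work over $\C$. All the sheaves and maps in the statements are defined over $\Q$, so the formulae hold over any field of characteristic zero. Chow rings of stacks are those of Edidin and Graham \cite{EG}, with integer coefficients.

Let $\h\subset\g$ be a Cartan subalgebra and $\alpha_1,\dots,\alpha_r$ the simple roots. For a positive root $\alpha$ let $e_\alpha,f_\alpha$ be root vectors for $\pm\alpha$. Put $f_i=f_{\alpha_i}$, and let $\n$ be the subalgebra generated by the $f_i$. We identify $\h$ with $\h^*$ by the invariant form for which long roots have square length $2$. Then $\alpha_i^\vee=\tau_i\alpha_i$ with $\tau_i\in\{1,2,3\}$, and we put $\ell_i=\tau_i\ell$. The weight, root and coroot lattices are $P\supset Q\supset Q^\vee$. We write $Q_+$ for the set of sums of simple roots, $P_\ell$ for the dominant weights of level at most $\ell$, $V_\lambda$ for the irreducible module with highest weight vector $v_\lambda$, and $\lambda^*$ for the highest weight of its dual. The elements $\rho$, $\varpi_i^\vee$ and $\nu_0$ are defined by
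\[
(\rho,\alpha_j)=|\alpha_j|^2/2,\qquad (\varpi_i^\vee,\alpha_j)=\delta_{ij},\qquad (\nu_0,\alpha_j)=2 .
\]
Thus $\nu_0\in Q^\vee$ is the sum of the positive coroots. We put $h_0=\ell|\nu_0|^2/2\in\Z$ and
\[
b(\eta,\beta)=\frac{|\eta-\beta|^2-|\eta|^2}{2k}.
\]

Throughout, $\chi=2g-2+n>0$ and $d\ge5$ is a fixed integer; any such $d$ will do. We write $\E=\V^\vee$, so that $c_i(\V)=(-1)^ic_i(\E)$. Since $\E=0$ unless $\sum\lambda_j\in Q$, we assume that this holds.

\section{Conformal blocks and principal subspaces}\label{sec:blocks}

\subsection{Integrable modules}
For $x\in\g$ write $x(l)=x\otimes\xi^l$ and $x(z)=\sum x(l)z^{-l-1}$. The integrable module $\cH_\lambda$ of level $\ell$ is graded by \emph{depth}, with $V_\lambda$ in depth $0$, and $x(l)$ lowers the depth by $l$. If $\cH_\lambda$ has a non-zero vector of weight $\beta$ and depth $N$, then \cite[Proposition 11.4]{Kac}
\begin{equation}\label{eq:kac}
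2\ell N\ge|\beta|^2-|\lambda|^2 .
\end{equation}
Since $N\ge0$ and $k>\ell$, it follows that
\begin{equation}\label{eq:kack}
2kN\ge|\beta|^2-|\lambda|^2,
\end{equation}
with equality only if $N=0$ and $\beta$ is in the Weyl orbit of $\lambda$.

Translation by $\nu\in Q^\vee$ lifts to a linear automorphism $T_\nu$ of $\cH_\lambda$. It adds $\ell\nu$ to the weights and, up to sign, conjugates $f_\alpha(l)$ to $f_\alpha(l+(\nu,\alpha))$ and $e_\alpha(l)$ to $e_\alpha(l-(\nu,\alpha))$. The vector $w_\nu=T_\nu v_0\in\cH_0$ has weight $\ell\nu$ and depth $\ell|\nu|^2/2$. By \eqref{eq:kac} it is a Virasoro primary vector. The representation theory of $\mathfrak{sl}_2$ gives
\begin{equation}\label{eq:step}
f_i\bigl((\nu,\alpha_i)+1\bigr)^{\ell_i}\,w_{\nu+\alpha_i^\vee}\in\C^*w_\nu .
\end{equation}

\subsection{Correlators and sewing}\label{sec:sewing}
An element $\phi$ of the fibre of $\E$ at $(C,p_1,\dots,p_n)$ is a linear form on $\bigotimes\cH_{\lambda_j}$ invariant under $\g$-valued functions on the punctured curve. Further smooth points carrying $\cH_0$ may be added freely, also in families. We use three standard facts.

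\smallskip
(C1) If $C$ is smooth and $T$ is a non-empty finite set of unmarked points, the fibre of $\E$ is the space of $\g\otimes\cO(C-T)$-invariant forms on $\bigotimes V_{\lambda_j}\otimes\cH_0^{\otimes T}$ \cite[Proposition 2.3]{Bea}.

\smallskip
(C2) Inserting primary vectors of $\cH_0$ at distinct moving points gives a \emph{correlator}. In the variable carrying a vector $w$ of depth $N$ it is a rational $N$-differential, regular on the smooth locus away from the other points. Its Laurent expansion at another point is obtained by applying the field $Y(w,\xi)$ to the vector carried by that point \cite[\S10.3]{FBZ}, \cite[\S2.4]{TUY}. The field of $f_i(-1)v_0$ is the current $f_i(z)$.

\smallskip
(C3) Let $R$ be the versal deformation ring of a stable pointed curve with dual graph $\Gamma$. Choose equations $x_ey_e=t_e$ at the nodes, and let $\widetilde C$ be the smooth formal curve over $R$ obtained by replacing each node with two discs. Let $\mu$ assign dual weights of level $\ell$ to the two halves of each edge, and let $\E_\mu$ be the corresponding module of invariant forms for $\widetilde C$. Let $\gamma_{\mu,N}$ be the depth $N$ part of the canonical invariant tensor of $\cH_\mu$ and $\cH_{\mu^*}$. Inserting $\sum_Nt_e^N\gamma_{\mu_e,N}$ at each node defines an isomorphism
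\[
\bigoplus_\mu\E_\mu\xrightarrow{\ \sim\ }\E\otimes R .
\]
Modulo $t_e$ it induces the factorisation isomorphism at $e$ \cite[\S6.2]{TUY}, \cite{L1}.

\smallskip
For $\sigma\in Q_+$ choose simple roots $\sigma_1,\dots,\sigma_m$ with sum $\sigma$. Put $\sigma_I=\sum_{a\in I}\sigma_a$, and let $S_\sigma$ be the group of permutations of $\{1,\dots,m\}$ which preserve $a\mapsto\sigma_a$. Given $\phi$ and vectors at some fixed points, the \emph{correlator of charge $\sigma$} is obtained by inserting the currents $f_{\sigma_1}(z_1),\dots,f_{\sigma_m}(z_m)$. If the fixed vectors are weight vectors, it vanishes unless $\sigma$ is their total weight.

\begin{lem}\label{lem:inj}
Let $(C,p_1,\dots,p_n)$ be a smooth connected stable pointed curve over a field containing $\C$, and $T$ a set of $d\chi$ further points. Put an extremal weight vector of $V_{\lambda_j}$ at $p_j$ and $w_{\nu_0}$ at each point of $T$. If $\phi\neq0$, then the total weight $\sigma$ lies in $Q_+$ and the correlator of charge $\sigma$ is not zero.
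\end{lem}

\begin{proof}
We may assume that the field is algebraically closed. For a positive root $\alpha$, the line bundle $A_\alpha=\cO((\nu_0,\alpha)T-\sum p_j)$ has degree at least $2g-1$. Hence $H^1(A_\alpha)=0$ and $h^0(A_\alpha)\ge g$. For each $i$ choose a general set $Y_i$ of $g$ points. Then $H^1(\cO(Y_i))=0$, and sections of $A_{\alpha_i}$ take arbitrary values on $Y_i$. Put $v_0$ at these points and let $v$ be the tensor product of all the vectors.

Let $\hat\g$ be the affine algebra of the set of all these points. Let $\hat\n$ be the sum of the copies of $\n((\xi))$ in it, and $\g_{\rm out}$ the algebra of $\g$-valued functions on the punctured curve. The values of $\phi$ on $U(\hat\n)v$ are iterated residues of correlators. So if the lemma fails, $\phi$ kills $U(\hat\n)v$.

Let $u$ act as $\exp f_i(-1)$ at the points of $Y_i$ and trivially elsewhere. Let $\mathfrak p\subset\hat\g$ be the stabiliser of the line through $v$. It contains the centre, the copies of $\h[[\xi]]$, and $e_\alpha\otimes s$ for all formal sections $s$ of $A_\alpha$. We claim that the subspace
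\[
\mathfrak m=\g_{\rm out}+\hat\n+\mathrm{Ad}(u)\mathfrak p
\]
is all of $\hat\g$. It contains the centre and the copies of $\h[[\xi]]$. For $y\in Y_i$ choose $s\in H^0(A_{\alpha_i})$ equal to $1$ at $y$ and to $0$ on the rest of $Y_i$. Then $e_{\alpha_i}\otimes s$ lies in $\g_{\rm out}\cap\mathfrak p$, so $(1-\mathrm{Ad}(u))(e_{\alpha_i}\otimes s)\in\mathfrak m$. Modulo what we already have, this element is $\alpha_i^\vee\otimes\xi^{-1}$ at $y$. As $H^1(\cO(Y_i))=0$, we conclude that $\mathfrak m$ contains all the copies of $\h((\xi))$. Induction on the height of $\alpha$, using $H^1(A_\alpha)=0$, now proves the claim.

By the Poincar\'e--Birkhoff--Witt theorem, $U(\hat\g)uv=U(\g_{\rm out})U(\hat\n)uv$. The left side is the whole tensor product, by irreducibility. The right side is killed by $\phi$, since $uv\in U(\hat\n)v$. Hence $\phi=0$.
\end{proof}

\subsection{Principal subspaces}
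Let $L\n=\n[\xi,\xi^{-1}]$. By \cite[\S1.3]{E}, this Lie algebra is generated by the $f_i(l)$ subject to the relations
\begin{equation}\label{eq:serre}
\begin{gathered}{}
[f_i(z),f_i(w)]=0,\qquad (z-w)[f_i(z),f_j(w)]=0,\\
\mathrm{ad}f_i(z_1)\cdots\mathrm{ad}f_i(z_{1-(\alpha_i^\vee,\alpha_j)})\,f_j(w)=0\qquad(i\ne j).
\end{gathered}
\end{equation}
The principal subspace of Feigin and Stoyanovsky \cite{FS} is $W_\lambda=U(L\n)v_\lambda\subset\cH_\lambda$. The next statement is known for $\mathfrak{sl}_2$ \cite{FS}, \cite[Theorem 3.1]{CLM}, in a convention that differs from ours by the diagram automorphism, and for $\lambda=0$ \cite[Theorem 4.1]{BK}. We deduce the general case from that of $\mathfrak{sl}_2$.

\begin{prop}\label{prop:pres}
Let $M=U(L\n)\otimes_{U(\n[\xi])}V_\lambda$, where $\xi\n[\xi]$ kills $V_\lambda$. The kernel of $M\to W_\lambda$ is generated by the coefficients of the series $f_i(z)^{\ell_i+1}v_\lambda$, $1\le i\le r$.
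\end{prop}

\begin{proof}
Under the affine $\mathfrak{sl}_2$ attached to $\alpha_i$, the vector $v_\lambda$ generates an irreducible integrable module of level $\ell_i$. By the case of $\mathfrak{sl}_2$, it is therefore enough to show that the kernel is generated by vectors with weights in $\bigcup_i(\lambda-\Z_{\ge0}\alpha_i)$.

Let $\nu\in Q^\vee$ be strictly dominant and $w=T_\nu v_\lambda$. By Chari and Venkatesh \cite[\S3]{CV}, the Demazure module $U(\g[\xi])w$ has the following defining relations: $w$ has weight $\lambda+\ell\nu$, it is killed by $\xi\h[\xi]$ and by all $e_\alpha(l)$ with $l\geq0$, and
\[
f_\alpha\bigl((\nu,\alpha)+1\bigr)w=0,\qquad f_\alpha\bigl((\nu,\alpha)\bigr)^{(\lambda,\alpha^\vee)+1}w=0,\qquad f_i(0)^{(\lambda+\ell\nu,\alpha_i^\vee)+1}w=0 .
\]
Conjugating by $T_\nu^{-1}$ and adding the centre turns $\g[\xi]$ into an algebra $\mathfrak q_-\oplus\mathfrak q_+$. Here $\mathfrak q_-$ is spanned by the $f_\alpha(l)$ with $l\ge-(\nu,\alpha)$, and $\mathfrak q_+$ by the centre, $\h[\xi]$ and the $e_\alpha(l)$ with $l\ge(\nu,\alpha)$. Inducing $V_\lambda$ from $\n[\xi]\oplus\mathfrak q_+$ to this algebra gives
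\[
M_\nu=U(\mathfrak q_-)\otimes_{U(\n[\xi])}V_\lambda\subset M .
\]
All the relations except the last hold in $M_\nu$. So the kernel of $M_\nu\to\cH_\lambda$ is $\sum_iU(\mathfrak q_-)U(\mathfrak q_+)y_i$, where $y_i$ has weight in $\lambda-\Z_{\ge0}\alpha_i$. The weights of $U(\mathfrak q_+)y_i$ lie between that of $y_i$ and $\lambda$, hence in $\lambda-\Z_{\ge0}\alpha_i$. Finally, $M$ is the union of the $M_\nu$.
\end{proof}

Put $W(\nu)=U(L\n)w_\nu=T_\nu W_0$. By \eqref{eq:step}, $W(\nu)\subset W(\nu+\alpha_i^\vee)$. For dominant $\nu$, the space $W(\nu)$ contains the Demazure module $U(\g[\xi])w_\nu$, and these modules exhaust $\cH_0$. Therefore
\begin{equation}\label{eq:union}
\cH_0=\bigcup_{N\ge1}W(N\nu_0).
\end{equation}

\section{The case of a smooth curve}\label{sec:smooth}

In this section we characterise the correlators on a fixed smooth curve $C$ by inequalities on their orders of vanishing.

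\subsection{}
Let $\Sigma\subset C$ be a finite set containing the marked points. A \emph{form of charge $\sigma$} is a rational section of $K_C^{\boxtimes m}$ on $C^m$ with poles only along the divisors $z_a=z_{a'}$ and $z_a\in\Sigma$. It is \emph{symmetric} if it is invariant under $S_\sigma$, acting by permutation of the tensor factors.

Let $Z\to C^m$ be the Fulton--MacPherson space, that is, the fibre of $\Mb_{g,|\Sigma|+m}\to\Mb_{g,|\Sigma|}$ over $(C,\Sigma)$. Its boundary has simple normal crossings. The components are the $D_I$ with $|I|\ge2$, where the points indexed by $I$ collide, and the $D_{I,x}$ with $I\neq\emptyset$, where they collide with $x\in\Sigma$. Regard a form $\Phi$ as a top degree form on $Z$, and let $o_I(\Phi)$ and $o_{I,x}(\Phi)$ be one more than its orders along $D_I$ and $D_{I,x}$. Concretely, $o_I-|I|+1$ is the order of $\Phi$ along the diagonal of $C^m$ indexed by $I$. If $\xi$ is a coordinate at $x$, then $o_{I,x}$ is the lowest degree of $\Phi$ in the $\xi_a=\xi(z_a)$, $a\in I$, where $d\xi_a$ has degree one.

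Given $\eta_x\in P_\Q$ for $x\in\Sigma$, put
\[
B_\eta=\sum b(\rho,\sigma_I)D_I+\sum b(\eta_x,\sigma_I)D_{I,x}.
\]
The sections of $K_Z-\lfloor B_\eta\rfloor$ are the forms with $o_I>b(\rho,\sigma_I)$ and $o_{I,x}>b(\eta_x,\sigma_I)$ for all $I$ and $x$.

\begin{lem}\label{lem:kv}
If $\zeta=\sum_x\eta_x-\sigma-(2g-2+|\Sigma|)\rho$ is strictly dominant, then $H^1(Z,K_Z-\lfloor B_\eta\rfloor)=0$.
\end{lem}

\begin{proof}
The divisor $-kB_\eta$ is the pullback from $C^m$ of
\[
\sum_{a,x}(\eta_x-\rho,\sigma_a)[z_a=x]-\sum_{a<a'}(\sigma_a,\sigma_{a'})[z_a=z_{a'}].
\]
Let $U\to C^m$ be a map from a smooth complete curve. On $C\times U$ consider the $P$-valued divisor $M=\sigma\,[\mathrm{pt}\times U]-\sum\sigma_a[\text{graph of }z_a]$. The degree on $U$ of the divisor above is $-\frac12M^2+\sum_a(\zeta,\sigma_a)\deg z_a$. As $M$ has degree zero on the fibres over $U$, the Hodge index theorem gives $M^2\le0$. Our divisor is thus the sum of a nef and an ample class on $C^m$. Hence $-B_\eta$ is nef and big, and the Kawamata--Viehweg theorem applies.
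\end{proof}

\subsection{}
Call a form \emph{admissible} if it is symmetric and $o_I>b(\rho,\sigma_I)$ for all $I$. Say that it has \emph{type $\lambda\in P_\ell$ at $x$} if $o_{I,x}\ge b(\lambda,\sigma_I)$ for all $I$. Say that it has \emph{poles bounded by $\nu\in Q^\vee$ at $x$} if its pole along $z_a=x$ has order at most $(\nu,\sigma_a)$ for all $a$.

Fix $x\in\Sigma$ and a coordinate $\xi$ at $x$. For an admissible form $\Phi$, let $f_i(l)\Phi$ be the residue of $\xi_a^l\Phi$ at $z_a=x$, for any $a$ with $\sigma_a=\alpha_i$; it is zero if there is no such $a$. This is an admissible form in the remaining variables.

\begin{lem}\label{lem:local}\mbox{}
\begin{enumerate}
\item Correlators of charge $\sigma$ are admissible. They have type $\lambda$ at a point carrying $v_\lambda$, and poles bounded by $\nu$ at a point carrying $w_\nu$.
\item The operators $f_i(l)$ define an action of $L\n$ on admissible forms. If $\Phi$ has type $\lambda$ at $x$, it is killed by the annihilator of $v_\lambda$ in $U(L\n)$. If it has poles bounded by $\nu$ at $x$, it is killed by the annihilator of $w_\nu$, and
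\begin{equation}\label{eq:atq}
o_{I,x}(\Phi)>b(k\nu+\eta,\sigma_I)\quad\text{for all $I$ and all dominant $\eta\in P_\Q$.}
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) The assertions at $v_\lambda$ and $w_\nu$ follow from (C2), \eqref{eq:kack} and the definition of $w_\nu$. For the first assertion, expand the variables in $I$ around one of them. By (C2), $o_I=N-1$, where $N$ is the depth of some non-zero vector of weight $-\sigma_I$ in $W_0$. Then $\sigma_I$ is a sum of at most $N$ positive roots $\alpha$, each of which satisfies $|\alpha|^2\le2(\rho,\alpha)$. The Cauchy--Schwarz inequality gives $|\sigma_I|^2\le2N(\rho,\sigma_I)$. With \eqref{eq:kac} we get
\[
2k\,b(\rho,\sigma_I)=|\sigma_I|^2-2(\rho,\sigma_I)\le|\sigma_I|^2(1-1/N)\le2\ell(N-1).
\]
This suffices if $N>1$. If $N=1$, then $\sigma_I$ is a non-simple positive root, so $b(\rho,\sigma_I)<0$.

(2) We use admissibility for three kinds of sets $I$.

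If $I=\{a,a'\}$, then $b(\rho,\sigma_I)=(\sigma_a,\sigma_{a'})/k>-1$. So $\Phi$ has at most a simple pole along $z_a=z_{a'}$, and none if $(\sigma_a,\sigma_{a'})\ge0$. The commutator of two residues at $x$ is computed by the residue along the diagonal, so the first two relations in \eqref{eq:serre} hold.

If $\sigma_I=\alpha_j+(1-(\alpha_i^\vee,\alpha_j))\alpha_i$, then $\rho-\sigma_I=s_is_j\rho$, where $s_i,s_j$ are the simple reflections. Hence $b(\rho,\sigma_I)=0$ and $o_I>0$. Let $a'\in I$ be the index with $\sigma_{a'}=\alpha_j$. Then $\Phi\prod_{a\in I-\{a'\}}(\xi_a-\xi_{a'})$ vanishes on the diagonal indexed by $I$, which is the third relation.

If $\sigma_I=(\ell_i+1)\alpha_i$, then $b(\rho,\sigma_I)=\ell_i(\ell_i+1)/\tau_ik\ge\ell_i$; this is the reason for the choice of $k$. So $\Phi$ vanishes on the diagonal indexed by $I$, that is, $f_i(z)^{\ell_i+1}\Phi=0$.

Suppose that $\Phi$ has type $\lambda$. For a positive root $\alpha$ we have $b(\lambda,\alpha)>-1$, so $f_\alpha(l)\Phi=0$ for $l>0$. For $u=(\lambda,\alpha_i^\vee)+1$ we have $b(\lambda,u\alpha_i)>0$, so $f_i(0)^u\Phi=0$. By Proposition \ref{prop:pres}, $\Phi$ satisfies all the defining relations of $W_\lambda$.

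Suppose that $\Phi$ has poles bounded by $\nu$. It is killed by the $f_i(l)$ with $l\ge(\nu,\alpha_i)$, which generate $T_\nu\n[\xi]T_\nu^{-1}$. By Proposition \ref{prop:pres} for $\lambda=0$, it satisfies the defining relations of $W(\nu)$. Applying \eqref{eq:kac} to the weight $\ell\nu-\sigma_I$ then gives $o_{I,x}\ge|\sigma_I|^2/2\ell-(\nu,\sigma_I)$, which implies \eqref{eq:atq}.
\end{proof}

\subsection{}
Now let $\Sigma$ consist of the marked points and a set $T$ of $d\chi$ further points. For $\overline\nu=(\nu_q)\in(Q^\vee)^T$, let $F(\overline\nu)$ be the space of admissible forms of charge $\sum\lambda_j+\ell\sum\nu_q$ which have type $\lambda_j$ at each $p_j$ and poles bounded by $\nu_q$ at each $q\in T$.

\begin{lem}\label{lem:lift}
Suppose that $(\sum\nu_q,\alpha_j)>3(\chi+1)$ for all $j$. Fix $q\in T$ and $i$, put $l=(\nu_q,\alpha_i)+1$, and let $\overline\nu'$ be obtained by adding $\alpha_i^\vee$ to $\nu_q$. Then every $\Phi\in F(\overline\nu)$ equals $f_i(l)^{\ell_i}\Phi'$ for some $\Phi'\in F(\overline\nu')$, the residues being taken at $q$.
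\end{lem}

\begin{proof}
Add a set $J$ of $\ell_i$ variables with root $\alpha_i$, and let $Z$ be the resulting space. For a small rational $\delta>0$ put
\[
\eta_{p_j}=\lambda_j+\delta\rho,\qquad \eta_{q'}=k\nu_{q'}+\rho\quad(q'\ne q),\qquad \eta_q=k\nu_q+\ell\alpha_i^\vee+\tfrac13\varpi_i^\vee .
\]
The strict inequalities for $\eta_{p_j}$ say exactly that a form has type $\lambda_j$ at $p_j$. Lemma \ref{lem:kv} applies, since
\[
\zeta=\tfrac13\textstyle\sum_{q'\in T}\nu_{q'}+\tfrac13\varpi_i^\vee-(\chi+1-n\delta)\rho .
\]
A direct computation gives
\begin{equation}\label{eq:bubble}
b(\eta_q,u\alpha_i)=-ul-\frac{u(\ell_i-u)}{\tau_ik}.
\end{equation}
In particular, the coefficient of $D=D_{J,q}$ in $B_\eta$ is the integer $-\ell_il$.

We claim that $\Psi=\Phi\cdot\prod_{a\in J}\xi_a^{-l-1}d\xi_a$ is a section of $K_Z+D-\lfloor B_\eta\rfloor$ near $D$. We have $o_{J,q}(\Psi)=-\ell_il$, so it remains to check the strict inequalities along the other boundary divisors which meet $D$.
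\begin{itemize}
\item For $D_{I,q}$ with $I\subsetneq J$, use \eqref{eq:bubble}.
\item For $D_I$ with $I\subset J$ and $|I|=u$, we have $o_I=u-1>u(u-1)/\tau_ik$.
\item For $D_I$ and $D_{I,x}$ with $I\cap J=\emptyset$ and $x\ne q$, use the hypotheses on $\Phi$ and \eqref{eq:atq}.
\item For $D_{J\sqcup I,q}$, the coefficient is $-\ell_il+b(k\nu_q+\frac13\varpi_i^\vee,\sigma_I)$. Since $o_{J\sqcup I,q}(\Psi)=-\ell_il+o_{I,q}(\Phi)$, we can again use \eqref{eq:atq}.
\end{itemize}

By Lemma \ref{lem:kv}, there is a global section $\widetilde\Phi$ of $K_Z+D-\lfloor B_\eta\rfloor$ which agrees with $\Psi$ on $D$. The operator $f_i(l)^{\ell_i}$ extracts a coefficient of degree $-\ell_il$. Applied to $\widetilde\Phi$ in the variables $J$, it gives $\Phi$. Applied in any other set $J'$ of variables with root $\alpha_i$, it gives zero, since $o_{J',q}(\widetilde\Phi)>-\ell_il$. Hence a suitable multiple $\Phi'$ of the symmetrisation of $\widetilde\Phi$ satisfies $f_i(l)^{\ell_i}\Phi'=\Phi$.

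The only condition for $\Phi'\in F(\overline\nu')$ that is not immediate is the bound on the poles at $q$. It follows from $b(\eta_q,\alpha_j)\ge-(\nu_q+\alpha_i^\vee,\alpha_j)$ for all $j$. These inequalities say that $3\rho+\alpha_i^\vee-\varpi_i^\vee$ is dominant, which is true because $(\alpha_i^\vee,\alpha_j^\vee)\ge-3$. If $\ell_i=1$, then $D$ is itself a divisor $z_a=q$, and the pole there has the permitted order $l+1$.
\end{proof}

\begin{prop}\label{prop:smooth}
Put $v_{\lambda_j}$ at $p_j$ and $w_{\nu_0}$ at each point of $T$. Taking the correlator is an isomorphism from the fibre of $\E$ at $C$ onto $F(\nu_0,\dots,\nu_0)$.
\end{prop}

\begin{proof}
The map is well defined by Lemma \ref{lem:local} and injective by Lemma \ref{lem:inj}.

One can pass from $0$ to $\nu_0$ by adding one simple coroot at a time, through points of the form $t\nu_0-\sum u_i\alpha_i^\vee$ with $t,u_i\in[0,1]$: follow the straight segment and round its coordinates down. Such a point has product at least $-2$ with every simple root. Do this repeatedly, at each point of $T$ in turn. Since $2d\chi-2>3(\chi+1)$, Lemma \ref{lem:lift} applies at every step. So a given $\Phi\in F(\nu_0,\dots,\nu_0)$ has an infinite sequence of successive lifts.

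Residues at different points commute. By Lemma \ref{lem:local}, taking residues in all the variables therefore attaches to an element of $F(\overline\nu)$ a linear form on $\bigotimes V_{\lambda_j}\otimes\bigotimes W(\nu_q)$, supported in weight zero. By the residue theorem in the last variable, this form is invariant under each $f_i\otimes\cO(C-T)$, hence under $\n\otimes\cO(C-T)$. By \eqref{eq:step}, the forms attached to the successive lifts extend one another after rescaling. By \eqref{eq:union} we obtain a form $\phi$ on $\bigotimes V_{\lambda_j}\otimes\cH_0^{\otimes T}$.

This space is a sum of finite dimensional $\g$-modules and $\phi$ is invariant under $\h+\n$, so $\phi$ is $\g$-invariant. Since $\g$ and $\n\otimes\cO(C-T)$ generate $\g\otimes\cO(C-T)$, (C1) shows that $\phi$ lies in the fibre of $\E$. Its correlator has the same iterated residues as $\Phi$ at a point of $T$, so it equals $\Phi$.
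\end{proof}

\section{The universal stable curve}\label{sec:stable}

\subsection{The sheaf $\cK$}\label{sec:K}
Let $S=\Mb_{g,n}$, let $\pr:\cC\to S$ be the universal curve, and put $\omega=\omega_{\cC/S}(\sum p_j)$. From now on
\[
\sigma=\sum_j\lambda_j+\ell d\chi\,\nu_0=\sigma_1+\dots+\sigma_m,\qquad X=\Mb_{g,n+m}.
\]
Let $\pi:[X/S_\sigma]\to S$ forget the last $m$ points, so that $\pi_*$ includes taking $S_\sigma$-invariants. These points define maps $z_a:X\to\cC$, and we put
\[
\omega_a=z_a^*\omega,\qquad \cA=\bigotimes_a\omega_a^{2d+1},\qquad \cD=\langle\omega^d,\omega^d\rangle^{-h_0}.
\]
Here $S_\sigma$ acts on $\cA$ by permuting the factors, and $\langle\ ,\ \rangle$ is the Deligne pairing. Thus $\cD$ is a line bundle on $S$ with first Chern class $-d^2h_0\kappa_1$.

The boundary divisors of $X$ which dominate $S$ are the $D_I$ and the $D_{I,p_j}$. Let $\Gamma$ be the dual graph of a point of $X$. We call an edge of $\Gamma$ \emph{horizontal} if it corresponds to one of these divisors, and \emph{vertical} otherwise. For a vertex $v$, let $\chi_v$ be the degree on the corresponding component of the pullback of $\omega$; it is zero if $\pi$ contracts the component. A \emph{flow} on $\Gamma$ assigns $\beta_h\in P$ to each half-edge $h$, with $\beta_h+\beta_{h'}=0$ for each edge $e=\{h,h'\}$, so that
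\[
\sum_{h\text{ at }v}\beta_h+\sum_{j\text{ at }v}\lambda_j-\sum_{a\text{ at }v}\sigma_a+\ell d\chi_v\nu_0=0
\]
at each vertex $v$. For real numbers $u_e\ge0$ indexed by the vertical edges, put
\[
\vartheta_\Gamma(u)=\min_{\beta}\sum_{e\text{ vertical}}u_e|\beta_e|^2,
\]
the minimum being over all flows. By Dickson's lemma finitely many flows suffice. Let $A_\Gamma$ be the set of integer vectors $(c_e)$, indexed by all the edges, such that
\begin{equation}\label{eq:A}
\begin{aligned}
c_e+|I|-1&>b(\rho,\sigma_I)&&\text{if $e$ corresponds to $D_I$,}\\
c_e&\ge b(\lambda_j,\sigma_I)&&\text{if $e$ corresponds to $D_{I,p_j}$,}\\
\textstyle\sum_{e\text{ vertical}}(c_e+1)u_e&>\vartheta_\Gamma(u)/2k&&\text{for all $u\ne0$.}
\end{aligned}
\end{equation}
Let $t_e$ be a local equation for the branch of the boundary corresponding to $e$. We define $\cK$ to be the sheaf of rational sections of $\cA$ which is locally
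\[
\cK=\sum_{c\in A_\Gamma}\Bigl(\prod_et_e^{c_e}\Bigr)\cA,\qquad\text{and we put}\qquad \W=\W_{g,\ovl}=\cD\otimes\pi_*\cK .
\]
The next proof identifies $\cK$ with a twisted multiplier ideal, which shows in particular that the local definitions agree.

\begin{prop}\label{prop:vanish}
$R^i\pi_*\cK=0$ for $i>0$.
\end{prop}

\begin{proof}
We may ignore $S_\sigma$ and work \'etale locally on $S$. Choose $N>0$ with $N|\beta|^2\in\Z$ for all $\beta\in P$. Let $\mathfrak a\subset\cO_X$ be generated locally by the monomials $\prod_{e\text{ vertical}}t_e^{N|\beta_e|^2}$, as $\beta$ runs over the flows. This is well defined, because the flows on a contraction of $\Gamma$ are exactly the restrictions of the flows on $\Gamma$. Let $f:Y\to X$ be a log resolution of $\mathfrak a$ and the boundary, and write $\mathfrak a\cO_Y=\cO(-NG)$. Omitting pullbacks from the notation, put
\[
H=2d\sum\omega_a-\sum b(\rho,\sigma_I)D_I-\sum b(\lambda_j+\delta\rho,\sigma_I)D_{I,p_j}-G/2k
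\]
for a small rational $\delta>0$. We have $K_{X/S}=\sum\omega_a+\sum(|I|-2)D_I-\sum D_{I,p_j}$. By Howald's theorem \cite{H}, the multiplier ideal of a rational power of a monomial ideal is generated by the $t^c$ for which $c+(1,\dots,1)$ is interior to the correspondingly scaled Newton polyhedron. Comparing with \eqref{eq:A} gives
\[
\cK=f_*\cO(K_{Y/S}+\lceil H\rceil).
\]
By the relative Kawamata--Viehweg theorem \cite[Theorem 1-2-3]{KMM}, applied to $Y\to X$ and to $Y\to S$, it suffices to show that $H$ is nef and big over $S$.

Let $\psi_j$ and $\psi_a$ be the cotangent classes on $X$, and put
\[
\Theta=\sum|\lambda_j|^2\psi_j+\sum|\sigma_a|^2\psi_a+4\ell d\sum\omega_a-\sum|\sigma_I|^2D_I-\sum|\lambda_j-\sigma_I|^2D_{I,p_j}-G.
\]
Modulo classes from $S$ we have $\psi_j=\sum_ID_{I,p_j}$ and $\psi_a=\omega_a+\sum_{I\ni a}D_I$. Hence
\[
2kH\equiv\Theta+\sum_az_a^*\Bigl(\bigl(\tfrac{4d}3-|\sigma_a|^2\bigr)\omega+\delta|\sigma_a|^2\sum_jp_j\Bigr).
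\]
The last sum is pulled back from a relatively ample class on the fibre power $\cC^m$, which is birational to $Y$. So we need only prove that $\Theta$ is nef over $S$.

Let $U\to Y$ be a map from a smooth complete curve lying over a point $[C]$ of $S$, and let $\Gamma$ be the dual graph at its generic point. After a finite cover, the family of curves over $U$ is glued from generically smooth families $Z_v\to U$. Their fibres are of compact type, because the stabilisation $C$ is constant. A flow $\beta$ on $\Gamma$ therefore extends uniquely to the dual graph of every fibre. Its monomial defines a map from a line bundle on $U$ to $\mathfrak a|_U$. These maps generate $\mathfrak a|_U$ at the generic point, so for some $\beta$ the composite with the surjection $\mathfrak a|_U\to\cO(-NG)|_U$ is non-zero.

This bounds $-G\cdot U$ from below. On a horizontal edge, $\beta_e$ is $\pm\sigma_I$ or $\pm(\lambda_j-\sigma_I)$. The conormal bundle of the branch corresponding to $e=\{h,h'\}$ has class $\psi_h+\psi_{h'}$. We obtain
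\[
\Theta\cdot U\ge\deg_U\Bigl(\sum|\lambda_j|^2\psi_j+\sum|\sigma_a|^2\psi_a+\sum_h|\beta_h|^2\psi_h+4\ell d\sum\omega_a\Bigr)-\sum_ym_y|\beta_y|^2,
\]
where $y$ runs over the nodes of the fibres of all the $Z_v$, and $m_y$ is the order on $U$ of the smoothing parameter of $y$.

On $Z_v$ consider the $P$-valued class
\[
M_v=\ell d\nu_0\,\omega+\sum\lambda_j[p_j]-\sum\sigma_a[z_a]+\sum\beta_h[h],
\]
where the sums are over the sections of $Z_v$, and $\omega$ is pulled back from $C$. We have $\omega^2=\omega\cdot[p_j]=0$ and $\omega\cdot[h]=\omega\cdot[h']$. So the lower bound above equals
\[
-\sum_v\Bigl(M_v^2+\sum_{y\in Z_v}m_y|\beta_y|^2\Bigr).
\]
The class $M_v$ has degree zero on the fibres, and its degree on one side of a node $y$ is $\pm\beta_y$. On the minimal resolution of $Z_v$, add a vertical divisor to $M_v$ so as to make its degree zero on every component of every fibre. The square of the new class is $M_v^2+\sum m_y|\beta_y|^2$, and it is at most zero by the Hodge index theorem. Hence $\Theta\cdot U\ge0$.
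\end{proof}

\subsection{Comparison over $\M_{g,n}$}
Since $\omega^d$ is relatively very ample, it has, \'etale locally on $S$, a section $s$ whose zeros form a set $T$ of $d\chi$ distinct smooth unmarked points. For a section $\phi$ of $\E$, take the correlator of Proposition \ref{prop:smooth} and multiply it by
\[
\prod_as(z_a)^2\prod_js(p_j)^{-(\lambda_j,\nu_0)},
\]
where $\omega|_{p_j}$ is trivialised by the residue. The result is a rational section of $\cA$ with values in the $h_0$-th power of the product of the cotangent lines at $T$. The derivative of $s$ identifies the cotangent line at $q\in T$ with $\omega^{-d}|_q$, and $s$ identifies $\bigotimes_q\omega^d|_q$ with $\langle\omega^d,\omega^d\rangle$. We thus obtain a rational section $\Phi_s(\phi)$ of $\cD\otimes\cA$.

\begin{lem}\label{lem:glue}
The section $\Phi(\phi)=\Phi_s(\phi)$ does not depend on $s$, and $\Phi$ is an isomorphism $\E\to\W$ over $\M_{g,n}$.
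\end{lem}

\begin{proof}
Fix a smooth curve, a form $\phi$ and general points $z_a$, and regard $\Phi_s$ as a rational function of $s\in H^0(C,\omega^d)$. By (C2) and \eqref{eq:kac}, the correlator vanishes to order at least $2h_0$ where two points of $T$ meet, and to order at least $(\lambda_j,\nu_0)$ where one of them meets $p_j$. It has a pole of order at most $2$ where one of them meets $z_a$. These orders match those of the factors $\prod_qs'(q)^{-h_0}$, $s(p_j)^{-(\lambda_j,\nu_0)}$ and $s(z_a)^2$. So $\Phi_s$ is regular for all $s\ne0$. It is homogeneous of degree
\[
2m-\sum_j(\lambda_j,\nu_0)-2h_0|T|=0,
\]
since each of the two identifications contributes $-h_0|T|$ and $2m=(\sigma,\nu_0)$. Hence it is constant.

Over $\M_{g,n}$, the sheaf $\cK$ is a line bundle on a smooth family, so $\pi_*\cK$ commutes with base change by Proposition \ref{prop:vanish}. Multiplication by $\prod s(z_a)^2$ identifies $F(\nu_0,\dots,\nu_0)$ with its fibre. Now apply Proposition \ref{prop:smooth}.
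\end{proof}

\subsection{Comparison at the boundary}
The sheaf $\W$ is torsion free, so Lemma \ref{lem:glue} lets us regard it as a sheaf of rational sections of $\E$.

\begin{prop}\label{prop:boundary}
In the notation of {\rm(C3)},
\[
\W\otimes R=\bigoplus_\mu\Bigl(\prod_et_e^{\epsilon(\mu_e)}\Bigr)\E_\mu .
\]
In particular, $\W$ is locally free and contained in $\E$.
\end{prop}

\begin{proof}
Let $\Gamma'$ be the dual graph of a point of $X$ over the closed point of $R$, and assume that it has no horizontal edges. It is obtained from $\Gamma$ by subdividing the edges into chains and distributing the $m$ new legs. For a non-zero vector $u$ of non-negative reals indexed by its edges, let $\val_u$ be the monomial valuation which gives the value $u_e$ to the parameter of $e$. By \eqref{eq:A}, a section $\Phi$ of $\cK$ over the locus of smooth curves extends over $R$ if and only if
\begin{equation}\label{eq:test}
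\val_u(\Phi)+\sum u_e>\vartheta_{\Gamma'}(u)/2k\quad\text{for all $\Gamma'$ and $u$.}
\end{equation}

\emph{Computation of the valuations.} Let $\phi\in\E_\mu$ and $\Phi=\Phi(\phi)$. Work in the completed local ring of $\cC^m$ at a general point of the image of the stratum $\Gamma'$. The factors involving $s$ are units there. Suppose that $z_1,\dots,z_p$ lie on the chain over a node $xy=t$, and number them so that $\val_u(x_1)\ge\dots\ge\val_u(x_p)$. We do the same at every node, but suppress the others from the notation. Then $\val_u$ is a monomial valuation in $t$ and the $x_a,y_a$.

The product $\Phi\prod_{a<a'}(x_a-x_{a'})$ is regular, since it is so in codimension one and $\cC^m$ is normal. In the region $|t|\ll|x_1|\ll\dots\ll|x_p|\ll1$, the expansion of $(x_a-x_{a'})^{\pm1}$ has no monomial of smaller value than the function itself. So $\val_u(\Phi)$ is the least value of a monomial in the expansion of $\Phi$ in this region. By (C2) and (C3), the expansion is obtained by inserting at the node
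\begin{equation}\label{eq:neck}
\sum_{N,l_1,\dots,l_p}t^N\prod_ax_a^{-l_a}\frac{dx_a}{x_a}\cdot\bigl(f_{\sigma_p}(l_p)\cdots f_{\sigma_1}(l_1)\otimes1\bigr)\gamma_{\mu,N}.
\end{equation}

Decompose $\gamma_{\mu,N}$ into weight vectors. As the operators are applied in turn, each edge $e$ of the chain receives a vector of $\cH_\mu$, of some depth $N_e$ and weight $\beta_e$. Summation by parts shows that $t^N\prod x_a^{-l_a}$ has value $\sum u_eN_e$. By $\h$-invariance on each component of $\widetilde C$, a term can contribute only if the $\beta_e$ form a flow. Hence \eqref{eq:kack} gives
\[
2k\val_u(\Phi)\ge\vartheta_{\Gamma'}(u)-\sum u_e|\mu_e|^2,
\]
where $\mu_e$ is the weight at the node below $e$. As $\epsilon(\mu)+1>|\mu|^2/2k$, the criterion \eqref{eq:test} shows that $\W\otimes R$ contains the asserted module.

\emph{The converse for one node.} Let $\phi=\sum t^{c_\mu}\phi_\mu$ belong to $\W\otimes R$, where $\phi_\mu\in\E_\mu$ is not divisible by $t$ for each $\mu$ that occurs. Choose $\mu$ so that $c_\mu-|\mu|^2/2k$ is least. We must show that this number exceeds $-1$.

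Suppose first that the node is non-separating. For a suitable $N>0$, zero is a weight of $V_{N\mu}$. By Littelmann's character formula \cite{Li}, it is the end point of a Lakshmibai--Seshadri path of shape $N\mu$. This gives a Bruhat chain $\beta_0>\dots>\beta_\varrho$ in the Weyl orbit of $\mu$ and numbers $u_i>0$ with
\[
\sum u_i=1,\qquad\sum u_i\beta_i=0 .
\]
For each $i\geq1$, some word in the $f_j$ takes the extremal vector of weight $\beta_{i-1}$ to a non-zero vector of weight $\beta_i$. Let $\Gamma'$ have a chain with $\varrho$ new vertices, the $i$-th carrying the letters of this word. The remaining charge is placed on the main vertex. It lies in $Q_+$ by Lemma \ref{lem:inj}, applied to $\phi_\mu$ over the fraction field of $R/t$, with extremal vectors of weights $\beta_\varrho$ and $-\beta_0$ at the two branches. The flows on $\Gamma'$ are the $(\beta_i+\zeta)_i$ with $\zeta\in P$, and
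\[
\sum u_i|\beta_i+\zeta|^2=|\mu|^2+|\zeta|^2 .
\]
So $\vartheta_{\Gamma'}(u)=|\mu|^2$.

If the node is separating, take $\varrho=0$, $\beta_0=\mu$ and $u_0=1$. Distribute the legs according to the charges given by Lemma \ref{lem:inj} on the two components. There is then only one flow, so $\zeta=0$ in what follows, and again $\vartheta_{\Gamma'}(u)=|\mu|^2$.

Consider the coefficient of $t^{c_\mu}\prod dx_a/x_a$ in the expansion of $\Phi(\phi)$. Suppose that a term of \eqref{eq:neck} for $\phi_{\mu'}$, of depth $N$ and with flow $(\beta_i+\zeta)$, contributes to it. Then $N\le c_\mu-c_{\mu'}$, so $2kN\le|\mu|^2-|\mu'|^2$ by the choice of $\mu$. On the other hand, averaging \eqref{eq:kack} with the weights $u_i$ gives $2kN\ge|\mu|^2+|\zeta|^2-|\mu'|^2$. Hence $\zeta=0$ and equality holds in \eqref{eq:kack}, so $N=0$ and $\mu'=\mu$. Up to a unit, the coefficient is therefore the correlator of $\phi_\mu\bmod t$ with the two extremal vectors, which is non-zero by Lemma \ref{lem:inj}. Thus $\val_u(\Phi(\phi))\le c_\mu$, and \eqref{eq:test} gives $c_\mu+1>|\mu|^2/2k$.

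\emph{The general case.} By the case of one node, $\W$ is contained in $\E$ at the generic point of each boundary divisor, with colength $\sum_\mu\epsilon(\mu)\operatorname{rk}\E_\mu$. For arbitrary $\Gamma$, the asserted module has the same colength along each branch, by factorisation. It is thus a free submodule of the torsion free module $\W\otimes R$ which agrees with it in codimension one. The two are equal.
\end{proof}

\section{The formula}\label{sec:formula}

\subsection{}
For a stable graph $\Gamma$, let $\Mb_\Gamma$ be the product of the moduli stacks of its vertices, and $\partial_\Gamma$ the boundary divisor of this product. Let $L_h$ be the cotangent line at a half-edge or leg $h$, and put $L_e=L_h\otimes L_{h'}$ for an edge $e=\{h,h'\}$. If $\Gamma$ is decorated, $\iota$ denotes the gluing map from the quotient stack of $\Mb_\Gamma$ by the automorphisms preserving the decoration. We write $f_!=\sum(-1)^iR^if_*$ for the direct image in $K$-theory.

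Let $\mathsf G$ be the finite set of isomorphism classes of triples $(\Gamma,\mu,c)$ of the following kind. The graph $\Gamma$ is stable of type $(g,n)$, the function $\mu$ assigns dual weights in $P_\ell$ to the two halves of each edge, and $c$ assigns to each edge an integer with $0\le c_e<\epsilon(\mu_e)$. For a vertex $v$, let $\W_v$ be the bundle of \S\ref{sec:K} for the genus and weights at $v$, or zero if the sum of these weights is not in $Q$. Put
\[
\cQ_{\Gamma,\mu,c}=\iota_*\Bigl(\bigotimes_v\W_v\otimes\bigotimes_{e=\{h,h'\}}\bigl(L_e^{c_e}\otimes(V_{\mu_h}\otimes V_{\mu_{h'}})^{\g}\bigr)\Bigr).
\]
The spaces of invariants are one dimensional and affect only the action of automorphisms.

Fix an integer $N$ which bounds from above the coordinates of the minimal elements of all the sets $A_\Gamma$ of \eqref{eq:A}. Let $\mathsf A$ be the finite set of pairs $(\Gamma,c)$, with $\Gamma$ stable of type $(g,n+m)$, $c\in A_\Gamma$ and all $c_e<N$. These pairs are taken up to isomorphisms which may permute the last $m$ legs by $S_\sigma$, and their automorphisms are understood in the same sense.

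\begin{thm}\label{thm:main}
Let $\g$ be a simple Lie algebra, $\ell\ge1$, $\ovl\in P_\ell^n$ and $2g-2+n>0$. The dual $\V^\vee$ of the bundle of conformal blocks on $\Mb_{g,n}$ has a finite filtration whose associated graded sheaf is $\bigoplus_{\mathsf G}\cQ_{\Gamma,\mu,c}$. Hence
\begin{equation}\label{eq:main}
[\V^\vee]=\sum_{\mathsf G}[\cQ_{\Gamma,\mu,c}],\qquad \sum_i(-1)^ic_i(\V)=\prod_{\mathsf G}\Bigl(\sum_ic_i(\cQ_{\Gamma,\mu,c})\Bigr)
\end{equation}
in $K^0(\Mb_{g,n})$ and $\mathrm{CH}^*(\Mb_{g,n})$, with integer coefficients. The bundles at the vertices are given by $\W_{g,\ovl}=\cD\otimes R\pi_*\cK$, and
\begin{equation}\label{eq:vertex}
[\W_{g,\ovl}]=[\cD]\sum_{(\Gamma,c)\in\mathsf A}(\pi\iota)_!\Bigl[\iota^*\cA\otimes\bigotimes_eL_e^{c_e}\otimes\cO(-N\partial_\Gamma)\Bigr].
\end{equation}
This last identity comes from a canonical filtration of $\cK$, so it may be used equivariantly at the vertices in \eqref{eq:main}.
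\end{thm}

\begin{proof}
Let $\cF'\subset\cF$ be torsion free coherent sheaves which agree away from the boundary. Locally, for a vector $\mathbf b$ of non-negative integers indexed by the branches of the boundary, put $\cF_{\mathbf b}=\cF\cap t^{-\mathbf b}\cF'$. The sheaves $\sum_{|\mathbf b|\le i}\cF_{\mathbf b}$ glue to a finite filtration from $\cF'$ to $\cF$, which we call the \emph{polar filtration}. Suppose that, after completion, $\cF'$ is free and $\cF$ is generated by Laurent monomials times the elements of a basis of $\cF'$. The associated graded sheaf is then locally the direct sum over $\mathbf b$ of the pieces $\cF_{\mathbf b}/\sum_{\mathbf b'<\mathbf b}\cF_{\mathbf b'}$. Such a piece is spanned by the monomials whose denominator is exactly $t^{\mathbf b}$. It is a sheaf on the intersection of the branches in $E=\{e:b_e>0\}$. This intersection is a local chart of $\Mb_\Gamma$ for a graph $\Gamma$ with edge set $E$, and its conormal bundle is $\bigoplus_{e\in E}L_e$.

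By Proposition \ref{prop:boundary}, this applies to $\W\subset\E$. The piece $\mathbf b$ is spanned by the $t^c\E_\mu$ with $c_e=\epsilon(\mu_e)-b_e\ge0$ for $e\in E$ and $c_e\ge\epsilon(\mu_e)$ for $e\notin E$. Filter it further by the images of $\E_{\mathbf b}\cap\mathcal I^i\E$, where $\mathcal I=(t_e)_{e\in E}$. By factorisation, $\mathcal I^i\E/\mathcal I^{i+1}\E$ is canonically the direct sum, over all weights $\mu$ on $E$ and exponents $c$ on $E$ with $|c|=i$, of the bundles
\[
\bigotimes_v\E_v\otimes\bigotimes_{e\in E}\bigl(L_e^{c_e}\otimes(V_{\mu_h}\otimes V_{\mu_{h'}})^{\g}\bigr),
\]
where $\E_v$ is the dual bundle of conformal blocks at $v$. Projection to the summands with $c=\epsilon(\mu)-\mathbf b$ kills the monomials with smaller denominator. It therefore embeds the $i$-th quotient of our piece in the sum of these summands. By Proposition \ref{prop:boundary} at each vertex, the image is obtained by replacing each $\E_v$ with $\W_v$. None of these maps depends on coordinates, so they glue. Summing over $\mathbf b$ and $i$ gives the filtration, and \eqref{eq:main} follows by the Whitney formula.

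Next apply the polar filtration to $\cA(-N\partial X)\subset\cK$. Consider a monomial with exponents $c_e<N$ on $E$ and exponents at least $N$ elsewhere. By the choice of $N$, it lies in $\cK$ if and only if $c\in A_\Gamma$. So the associated graded sheaf of $\cK$ is the sum of the direct images under $\iota$ of the line bundles in \eqref{eq:vertex}. Proposition \ref{prop:vanish} completes the proof.
\end{proof}

\begin{rems}\mbox{}
\begin{enumerate}
\item For $g=0$ the theorem computes the same classes as \cite[Theorem 3.2]{F}, by a different expression in which no denominators occur.
\item If $|\mu|^2<2k$ for all $\mu\in P_\ell$, as for $\mathfrak{sl}_2$ with $\ell\le4$, then $\mathsf G$ has one element and $\V^\vee\cong\cD\otimes R\pi_*\cK$ on all of $\Mb_{g,n}$.
\end{enumerate}
\end{rems}

\subsection{}
The auxiliary points can be eliminated. On $\Mb_\Gamma$ we have the cotangent lines and, for each vertex $v$, the vector bundles $R^i\pr_*\omega_v^N$ with $i\in\{0,1\}$ and $N\in\Z$. Take a finite set of these bundles stable under $\Aut\Gamma$, and let $G$ be the product of the corresponding general linear groups. A representation of $G\rtimes\Aut\Gamma$ defines a vector bundle on $[\Mb_\Gamma/\Aut\Gamma]$. We call its direct image on $\Mb_{g,n}$ a \emph{standard sheaf}. These are the analogues in $K$-theory of the decorated strata classes which span the tautological ring.

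\begin{cor}\label{cor:standard}
The class $[\V^\vee]$ is an integer linear combination of classes of standard sheaves. Hence each $c_i(\V)\in\mathrm{CH}^i(\Mb_{g,n})$ is a polynomial with integer coefficients in Chern classes of standard sheaves.
\end{cor}

\begin{proof}
Let $\Gamma'$ be a stable graph of genus $g$ with the $n$ given legs and some extra legs. Let $H$ be a finite group acting on $\Gamma'$, possibly permuting the extra legs. Call an $H$-equivariant line bundle on $\Mb_{\Gamma'}$ \emph{monomial} if it is a product of powers of cotangent lines and of a bundle $\cO(B)$, with $B$ supported on the boundary, and with $B$ and the exponents invariant under $H$.

On every stratum, $\cD$ restricts to the product of the bundles $\cD_v$ of the vertices, and each of these is a product of powers of determinants of the $R^i\pr_*\omega_v^N$. So tensoring with $\cD$ preserves standard sheaves. The line bundles in \eqref{eq:vertex} are monomial. By Theorem \ref{thm:main}, it is enough to treat the direct image of a monomial line bundle under $[\Mb_{\Gamma'}/H]\to\Mb_{g,n}$.

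We use induction on $\dim\Mb_{\Gamma'}$. By the polar filtration, changing $B$ changes the class by direct images of monomial line bundles on smaller strata. So we may choose $B$ as we like. Let $\Gamma$ be the stable graph obtained by forgetting the extra legs. Then $\Mb_{\Gamma'}$ is a product of stacks $\Mb_{g_v,n_v+m_v}$, one for each vertex of $\Gamma$, and of genus zero factors which are mapped to a point. Choose $B$ so that, on each factor of the first kind, the line bundle is pulled back from the $m_v$-th fibre power of the universal curve over $\Mb_{g_v,n_v}$, where it is a product of powers of the $z_a^*\omega_v$ and of cotangent lines from the base.

This fibre power has toric, hence rational, singularities. By the K\"unneth formula, each higher direct image on $\Mb_\Gamma$ is a sum of tensor products of bundles $R^i\pr_*\omega_v^N$, powers of cotangent lines, and constant vector spaces. The group $H$ acts by permuting the factors and by linear maps of the constant spaces. Taking invariants under the kernel of $H\to\Aut\Gamma$ and inducing to $\Aut\Gamma$, we get a standard sheaf.
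\end{proof}

\section{Restriction to $\M_{g,n}$}\label{sec:open}

\subsection{A product formula}
Let $\Xi_\lambda(y;q)$ be the character of $W_\lambda$: the coefficient of $y^\beta q^N$, for $\beta\in Q_+$, is the dimension of its subspace of weight $\lambda-\beta$ and depth $N$. Define integers $n_{\beta,N}$, for $\beta\neq0$, by
\begin{equation}\label{eq:n}
\Xi_0(y;q)=\prod_{\beta,N}\ \prod_{i\ge0}(1-y^\beta q^{N+i})^{-n_{\beta,N}}.
\end{equation}
Factorisations of this shape are familiar from the work of Kontsevich and Soibelman \cite{KS}. Explicit formulae for $\Xi_0$ may be found in \cite{FS}, \cite{BK} and the references there. For example, $\Xi_0=\sum_iy^iq^{i^2}/(1-q)\cdots(1-q^i)$ for $\mathfrak{sl}_2$ at level $1$.

Put $\Sym_y(E)=\sum_iy^i[\Sym^iE]$ for a vector bundle $E$, and extend this multiplicatively to $K^0$. Let $K=\omega_{\cC/S}$.

\begin{thm}\label{thm:product}
For each $\beta$, only finitely many $n_{\beta,N}$ are non-zero, and the coefficient of $y^\beta$ in $\Xi_\lambda/\Xi_0$ is a polynomial in $q$. In $K^0(\M_{g,n})$, the class $[\V^\vee]$ is the coefficient of $y^\sigma$ in
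\[
[\cD]\ \prod_{j=1}^n\frac{\Xi_{\lambda_j}}{\Xi_0}(y;L_j)\ \prod_{\beta,N}\Sym_{y^\beta}\Bigl(\pr_!\bigl[K^N\otimes\omega^{d(\nu_0,\beta)}\bigr]\Bigr)^{n_{\beta,N}}.
\]
\end{thm}

\begin{proof}
Consider any smooth family of curves, possibly disconnected, with $n$ disjoint sections and line bundles $F_1,\dots,F_r$ trivialised along them. Write $F^\beta=\bigotimes F_i^{m_i}$ for $\beta=\sum m_i\alpha_i$. For any charge, the first two conditions in \eqref{eq:A} define a line bundle $\cK$ on the relative Fulton--MacPherson space, with $z_a^*F^{\sigma_a}$ in place of $\omega_a^{2d}$. The induction in the proof of Corollary \ref{cor:standard} applies to it. It expresses $\pi_!\cK$ as a polynomial in the $L_j^{\pm1}$ and the symmetric powers of the classes $\pr_![K^N\otimes F^\beta]$, with integer coefficients independent of the family. Let $\mathcal Z$ be the generating series of these universal polynomials over all charges.

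The coefficients of $\mathcal Z$ lie in a torsion free ring, namely a tensor product of $\Z[L_1^{\pm1},\dots,L_n^{\pm1}]$ and of one ring of symmetric functions for each $(\beta,N)$. So we may determine them over $\Q$, as polynomials in the power sums $p_{c,\beta,N}$, $c\ge1$.

The induction consists of canonical filtrations and the K\"unneth formula. It therefore also computes the trace of an automorphism $\gamma$ on the symmetric sections of $\cK$ when the curve is a disjoint union of affine lines. Here $p_{c,\beta,N}$ is to be replaced by the trace of $\gamma^c$ on $H^0(K^N\otimes F^\beta)$. All these traces are convergent series if a power of $\gamma$ multiplies the coordinates by numbers of absolute value less than $1$.

The sum over all charges of the spaces of symmetric sections is the tensor product of the corresponding spaces for the lines. For a line whose origin is marked by $\lambda$, this space is the graded dual of $W_\lambda$. Indeed, by Lemma \ref{lem:local} a section is determined by a linear form on $W_\lambda$, and all the matrix coefficients of $f_{\sigma_1}(z_1)\cdots f_{\sigma_m}(z_m)v_\lambda$, being correlators on $\mathbb P^1$, are sections. For an unmarked line we get $W_0$ in the same way.

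Suppose that $\gamma$ permutes $c$ unmarked lines cyclically, and that $\gamma^c$ multiplies their coordinates by $q$ and the trivialisation of $F_i$ by $u_i$. These lines multiply the value of $\mathcal Z$ by $\Xi_0(y^cu;q)$. They add
\[
c\,u^{i\beta}q^{iN}/(1-q^i)
\]
to $p_{ci,\beta,N}$ for each $i\ge1$, and nothing to the other power sums. These contributions satisfy no non-trivial linear relation, as one sees by taking $c$ to be the largest first index occurring in a supposed relation. Their finite sums are therefore Zariski dense in any finite set of the variables.

For $n=0$ it follows that $\log\mathcal Z$ is additive, hence linear, in the power sums. By homogeneity,
\[
\log\mathcal Z=\sum a_{c,\beta,N}\,y^{c\beta}p_{c,\beta,N}/c,
\]
with finitely many non-zero constants $a_{c,\beta,N}$ for each $c$ and $\beta$. Evaluating on one cycle of length $c$ gives
\[
\log\Xi_0(y;q)=\sum_{i,\beta,N}a_{ci,\beta,N}\,\frac{y^{i\beta}q^{iN}}{i(1-q^i)}
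\]
for every $c$. Comparing with \eqref{eq:n}, by induction on the height of $\beta$, we find $a_{c,\beta,N}=n_{\beta,N}$. This proves the first finiteness assertion and gives the product of symmetric powers.

For general $n$, add one line for each marked point, with $\gamma$ acting on its coordinate by $L_j$. Its factor is $\Xi_{\lambda_j}(y;L_j)$, whereas an unmarked line with the same power sums gives $\Xi_0(y;L_j)$. By density, the series for $n$ marked points is that for $n=0$ times $\prod_j\Xi_{\lambda_j}/\Xi_0$. This also proves the second finiteness assertion. Finally, take $F_i=\omega^{2d}$ and apply Lemma \ref{lem:glue} and Proposition \ref{prop:vanish}.
\end{proof}

\subsection{Torsion}
In the rational cohomology of $\M_g$, each $c_i(\V)$ is a multiple of the $i$-th power of the first Chern class of the Hodge bundle \cite{MOPPZ}. The integral classes contain more. Let $r_g$ be the rank of $\V$ on $\M_g$.

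\begin{cor}\label{cor:torsion}
Let $p$ be an odd prime and $C\to C'$ a connected \'etale $\Z/p$-cover of smooth curves of genera $g$ and $g'\ge2$. Under the resulting map $B(\Z/p)\to\M_g$, the total Chern class of $\V$ pulls back to
\[
(1-x^{p-1})^{(r_g-r_{g'})/p}\in\mathrm{CH}^*(B(\Z/p))=\Z[x]/(px).
\]
\end{cor}

\begin{proof}
The class $\pr_![K^N]$ is $\chi(C',K_{C'}^N)$ times the regular representation. The latter has trivial determinant, so $\cD$ is trivial. A non-trivial element of $\Z/p$ has trace $(1-y^p)^{-1}$ on $\Sym_y$ of the regular representation. The charge $\sigma$ for $C$ is $p$ times that for $C'$. Applying Theorem \ref{thm:product} to both curves, we see that this element has trace $r_{g'}$ on $\V^\vee$. So $\V$ is the sum of $r_{g'}$ trivial representations and $(r_g-r_{g'})/p$ regular ones. The regular representation has total Chern class $\prod_{i=0}^{p-1}(1+ix)=1-x^{p-1}$.
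\end{proof}

For example, take $\mathfrak{sl}_2$ at level $1$, so that $r_g=2^g$, and take $g'=2$. Then $c_{p-1}(\V)$ has non-zero pullback from $\M_{p+1}$ unless $p^2$ divides $2^{p-1}-1$. The first Chern class of the Hodge bundle pulls back to zero. For such $p$, the class $c_{p-1}(\V)$ is therefore not a multiple of its $(p-1)$-st power, even after inverting all other primes.

\section{Questions}\label{sec:questions}

The third condition in \eqref{eq:A} involves the whole dual graph. For this reason the proof of Theorem \ref{thm:product} does not extend to nodal curves.

\begin{ques}
Is there a product formula for the coefficients in Corollary \ref{cor:standard} over all of $\Mb_{g,n}$?
\end{ques}

The number $\ell+h^\vee$ governs the formulae of \cite{F} and \cite{MOPPZ}, but it does not occur in ours.

\begin{ques}
Can those formulae be derived from Theorem \ref{thm:main} by a direct computation?
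\end{ques}

Our argument depends on the principal subspaces, for which we know no general substitute.

\begin{ques}
Does Corollary \ref{cor:standard} hold for the bundles attached to all the vertex algebras considered in \cite{DGT}?
\end{ques}

\end{document}
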